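\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{main}{Main Theorem}
\newtheorem*{crr}{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\wt}{\widetilde}
\newcommand{\reg}{\mathrm{reg}}
\DeclareMathOperator{\Spec}{Spec}
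\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\pr}{pr}

\title[An algebraicity criterion for analytic spaces]{An algebraicity criterion for analytic spaces with arbitrary singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which complex analytic spaces $X$ are locally isomorphic to algebraic ones. This happens exactly when the jets of the singularities of $X$ form countable unions of semialgebraic sets, so that the transcendence of moduli found by Whitney is the only obstruction. If $X$ is Stein, the same condition implies that every relatively compact open subset of $X$ is isomorphic to an open subset of an affine scheme of finite type. The results extend to maps, and the passage from local to global also holds for compact real analytic spaces.
\end{abstract}

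\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

The subject of this paper is the problem of describing a complex analytic space $X$ by polynomial equations. One calls $X$ algebraic at a point $x$ if the germ $(X,x)$ is isomorphic to a germ of a scheme of finite type over $\CC$. Whitney \cite{whitney} discovered that this can fail. For instance, the surface
\[
xy(x+y)(x-ty)(x-e^{t}y)=0
\]
has five sheets through the $t$-axis, and the two cross-ratios of their tangent planes trace out a transcendental curve. On an algebraic surface they would trace out an algebraic one. On the other hand, isolated singularities are always algebraic \cite{artin,tougeron}, and every analytic germ is homeomorphic to an algebraic germ \cite{mostowski,bpr}.

These facts lead to a local and a global question.
\begin{itemize}
\item Which spaces are locally algebraic? Beyond isolated singularities, the known results give sufficient conditions for special classes of germs, see e.g.\ \cite{adkins,bk,kucharz}. They do not tell whether there are obstructions of a different nature from Whitney's.
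\item Do local algebraic models fit together? Stout \cite{stout} proved that Stein manifolds are exhausted by open subsets of affine varieties, and Lempert \cite{lempert} extended this to reduced Stein spaces with isolated singularities. As noted in \cite[\S1]{dls}, Whitney's example rules out such a theorem for all Stein spaces, but it says nothing about those that are locally algebraic. For real analytic sets and functions, sufficient conditions for global algebraicity were given in \cite{bks}.
\end{itemize}

We answer both questions. To express what goes wrong in Whitney's example, put $\cE_k=\CC[y_1,\ldots,y_n]/(y)^{k+1}$ and collect the truncated systems of equations that occur somewhere on $X$:
\[
\Sigma^k_{n,p}(X):=\big\{P\in\cE_k^{\,p}:\ \cE_k/(P)\cong\cO_{X,x}/\fm_x^{k+1}\ \text{for some}\ x\in X\big\}.
\]
We say that $X$ has \emph{semialgebraic moduli} if each of these subsets of a finite dimensional vector space is a countable union of semialgebraic sets. Our answer reads as follows (see Thm.~\ref{thm:main}).

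\begin{main}
For a second countable complex space $X$, not necessarily reduced, the following are equivalent:
\begin{enumerate}
\item $X$ has semialgebraic moduli,
\item $X$ is algebraic at every point.
\end{enumerate}
If $X$ is Stein, then they are also equivalent to:
\begin{enumerate}[resume]
\item every relatively compact open subspace of $X$ is isomorphic to an open subspace of the analytification of an affine scheme of finite type over $\CC$.
\end{enumerate}
\end{main}

The implications $(3)\Rightarrow(2)\Rightarrow(1)$ are elementary, and the second one is Whitney's argument in general form. The content lies in their converses. Condition (1) only involves the set of isomorphism classes of finite jets, and ignores how these are distributed over $X$. It holds, for example, when only countably many types of singularities occur. This covers analytic spaces with symplectic singularities and analytic klt threefolds (see Cor.~\ref{cor:classes}).

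We prove the theorem for spaces equipped with a map to $\CC^q$, so that it also characterizes the holomorphic maps that are locally right equivalent to Nash maps. The proof is moreover compatible with complex conjugation. This yields a global algebraization theorem for compact real analytic spaces (see Thm.~\ref{thm:real}), with the following special case.

\begin{crr}
Let $M$ be a compact Nash submanifold of $\RR^n$ and $\varphi\colon M\to\RR^q$ a real analytic map. Assume that every germ of $\varphi$ becomes Nash after an analytic change of coordinates in the source. Then $\varphi\circ\psi$ is a Nash map for some analytic diffeomorphism $\psi$ of $M$.
\end{crr}

\bigskip
\textbf{Overview of the paper.}

In Section~\ref{sec:setup}, we write $X$ as the inverse image of an algebraic subscheme $V_\lambda$ of a smooth affine scheme $S_\lambda$ under a holomorphic embedding $f_\lambda$. Popescu's theorem provides a directed system of such presentations. Its use for rings of analytic functions on compact sets goes back to Coste--Ruiz--Shiota \cite{crs} and Lempert \cite{lempert}. Approximating $f_\lambda$ by a Nash map gives an algebraic space near $X$, which in general has different singularities. We therefore need $X$ to be rigid under perturbations of $f_\lambda$.

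\smallskip
In Sections~\ref{sec:first} and \ref{sec:inf}, we treat this rigidity problem to first order. Perturbations of $f_\lambda$ induce a sheaf $\cM_\lambda$ of first order deformations of $X$. Where it vanishes, a later embedding $f_\nu$ is transverse to the vector fields preserving $V_\nu$ (see Prop.~\ref{prop:transverse}). The central step is that semialgebraic moduli force $\cM_\lambda$ to vanish for large $\lambda$ (see Thm.~\ref{thm:inf}).

\smallskip
In Section~\ref{sec:rigidity}, we integrate these vector fields, in the manner of Moser \cite{moser} and Mather \cite{mather}, and deduce the Main Theorem. Section~\ref{sec:app} contains the applications. The Appendix lists the results on Stein compacta and regular rings that we quote.

\section{Background and setup}\label{sec:setup}

\subsection{Spaces over $\CC^q$ and their moduli}

Complex spaces are Hausdorff and second countable, and they may be non-reduced. We fix an integer $q\geq0$. A \textbf{space over $\CC^q$} is a complex space $X$ with a holomorphic map $\varphi\colon X\to\CC^q$, and isomorphisms are required to commute with these maps. The case $q=0$ is that of the Introduction.

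\begin{defi}
An \textbf{affine model} is the analytification of an affine scheme of finite type over $\CC$, together with an algebraic morphism to $\CC^q$. A space $X$ over $\CC^q$ is \textbf{algebraic at} $x$ if a neighborhood of $x$ is isomorphic to an open subspace of an affine model.
\end{defi}

For smooth $X$, this says that $\varphi$ is a Nash map in suitable local coordinates around $x$.

Given integers $n,k\geq1$ and $p\geq0$, we set
\[
\cE_k:=\CC[y_1,\ldots,y_n]/(y)^{k+1},\qquad r:=p+q.
\]
An element $P=(P',P'')\in\cE_k^{\,p}\times\cE_k^{\,q}=\cE_k^{\,r}$ defines a space over $\CC^q$, namely $\Spec\cE_k/(P')$ with the map $P''$. A point $x\in X$ also defines one, namely $X^{(k)}_x:=\Spec\cO_{X,x}/\fm_x^{k+1}$ with the restriction of $\varphi$.

\begin{defi}
Let $\Sigma^k_{n,p}(X)\subset\cE_k^{\,r}$ be the set of all $P$ which define a space isomorphic to $X_x^{(k)}$ for some $x\in X$. We say that $X$ has \textbf{semialgebraic moduli} if every $\Sigma^k_{n,p}(X)$ is a countable union of semialgebraic subsets of the real vector space underlying $\cE_k^{\,r}$.
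\end{defi}

\begin{lemma}\label{lem:necessary}
Assume that the non-algebraic germs of $X$, if any, fall into countably many isomorphism classes. Then $X$ has semialgebraic moduli.
\end{lemma}
\begin{proof}
First let $Y\subset\CC^l$ be an affine model. An isomorphism between the space defined by $P$ and $Y_a^{(k)}$ is given by two polynomial maps of degree at most $k$. They must respect the base points, the ideals and the maps to $\CC^q$, and be mutually inverse modulo the ideals. After introducing multipliers for the ideal memberships, these are finitely many polynomial equations in $P$, $a$ and auxiliary coefficients. By the Tarski--Seidenberg theorem, $\Sigma^k_{n,p}(Y\cap\mathbb{B})$ is semialgebraic for every ball $\mathbb{B}\subset\CC^l$.

The points at which $X$ is algebraic are covered by countably many open subspaces of the form $Y\cap\mathbb{B}$. The other points contribute countably many spaces $X_x^{(k)}$, each of which is itself an affine model.
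\end{proof}

\subsection{Algebraic presentations}\label{subsec:presentations}

We will work in the following situation.

\medskip
\noindent\fbox{\parbox{0.97\textwidth}{
\begin{itemize}[leftmargin=1.5em]
\item $K\subset\CC^n$ is a product of closed discs or rectangles with non-empty interior $\Omega$, and $A=\cO(K)$ is the ring of germs of holomorphic functions along $K$.
\item $H=(F,G)\in A^p\times A^q=A^r$.
\item $X\subset\Omega$ is the subspace defined by the ideal $(F)$, and $\varphi=G|_X$.
\end{itemize}}}
\medskip

For $z\in\Omega$, we write $\cO_z$ for the ring of germs of holomorphic functions on $\CC^n$ at $z$, and $A_z$ for the localization of $A$ at the maximal ideal of $z$. By \ref{A:frisch} and \ref{A:popescu} in the Appendix, we can fix a presentation
\[
A=\varinjlim B_\lambda
\]
as a directed colimit of smooth $\CC$-algebras of finite type. The homomorphism $B_\lambda\to A$ is the pullback by a holomorphic map $f_\lambda$ from a neighborhood of $K$ to $S_\lambda:=\Spec B_\lambda$.

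We lift $H$ and the coordinates $x_1,\ldots,x_n$ to some $B_{\lambda_0}$, and only keep the indices $\lambda\geq\lambda_0$. The lifted coordinates give a left inverse of $f_\lambda$, so that $f_\lambda$ is an embedding. The image in any $B_\lambda^{\,r}$ of the lift of $H$ is denoted by $\wt H=(\wt F,\wt G)$. If $V_\lambda\subset S_\lambda$ is the subscheme defined by $\wt F$, then over $\Omega$ we have
\[
X=f_\lambda^{-1}(V_\lambda),\qquad\varphi=(\wt G\circ f_\lambda)|_X.
\]
Let $B_{\lambda,z}$ be the localization of $B_\lambda$ at the point $f_\lambda(z)$. The point of having a directed system is that analytic relations eventually become algebraic.

\begin{lemma}\label{lem:descent}
Let $a,b_1,\ldots,b_m\in B_{\lambda,z}^{\,s}$. If $a\circ f_\lambda$ is an $\cO_z$-linear combination of the $b_j\circ f_\lambda$, then $a$ is a $B_{\mu,z}$-linear combination of the $b_j$ for all large $\mu\geq\lambda$.
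\end{lemma}
\begin{proof}
Since $A_z\to\cO_z$ is faithfully flat, the coefficients can be taken in $A_z$. Since $A_z=\varinjlim B_{\mu,z}$, the coefficients and the relation come from some $B_{\mu,z}$.
\end{proof}

\section{First order deformations inside a presentation}\label{sec:first}

In this section, we describe the first order deformations of $X$ obtained by moving $f_\lambda$. We then show that their triviality can be improved to a transversality property by increasing $\lambda$.

\subsection{The Kodaira--Spencer sheaves}

A first order variation of $H$ is trivial if it comes from changing the coordinates and from adding multiples of the equations. Following \cite{mather}, we therefore consider the coherent sheaves
\[
\cT:=\sum_{i=1}^n\cO\,\frac{\partial H}{\partial x_i}+(F)\,\cO^r\subset\cO^r,\qquad\cQ:=\cO^r/\cT
\]
on a neighborhood of $K$. Note that $\cT$ can be computed in any local coordinates.

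\begin{defi}
The \textbf{Kodaira--Spencer sheaf} $\cM_\lambda\subset\cQ$ is the coherent subsheaf generated by the classes of $(\xi\wt H)\circ f_\lambda$, for $\xi\in\Der_\CC(B_\lambda)$. We put
\[
Z:=\Omega\cap\bigcap_\lambda\supp\cM_\lambda.
\]
\end{defi}

\begin{lemma}\label{lem:Z}
For $\mu\geq\lambda$, we have $\cM_\mu\subset\cM_\lambda$. The set $Z$ is a closed analytic subset of $X$, and near any point of $\Omega$ it coincides with $\supp\cM_\lambda$ for large $\lambda$.
\end{lemma}
\begin{proof}
The inclusion follows from the chain rule for the morphism $S_\mu\to S_\lambda$, since $\wt H$ is pulled back from $S_\lambda$. We have $Z\subset X$ because $\cQ$ is supported on $X$. The remaining assertions follow from \ref{A:noether}.
\end{proof}

\subsection{Transversality}

The vector fields preserving both $V_\lambda$ and $\wt G|_{V_\lambda}$ form the finitely generated $B_\lambda$-module
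\[
\Theta_\lambda:=\big\{\xi\in\Der_\CC(B_\lambda):\ \xi\wt H\in(\wt F)B_\lambda^{\,r}\big\}.
\]
The next notion is a version of Damon's algebraic transversality \cite{damon}.

\begin{defi}
We call $f_\lambda$ \textbf{transverse at} $z\in\Omega$ if the image of $d_zf_\lambda$ and the values of the elements of $\Theta_\lambda$ at $f_\lambda(z)$ together span $T_{f_\lambda(z)}S_\lambda$.
\end{defi}

This is an open condition on $z$. It is stronger than the vanishing of $\cM_{\lambda,z}$, as one sees from the plane $s=0$ and the hypersurface $xy=s^2$. However, the difference disappears along the directed system.

\begin{prop}\label{prop:transverse}
Let $L\subset\Omega\setminus Z$ be compact. Then there is an index $\nu$ such that $f_\nu$ is transverse at every point of $L$.
\end{prop}
\begin{proof}
Fix an index $\lambda$ and a point $z\in\Omega$. Choose regular parameters $w_1,\ldots,w_m$ of $B_{\lambda,z}$ such that $d_zf_\lambda$ takes $\partial/\partial x_i$ to $\partial/\partial w_i$ for $i\leq n$, and set $h_j:=\partial\wt H/\partial w_j$. For a local homomorphism $B_{\lambda,z}\to R$, denote by $\Jac(R)\subset\big(R/(\wt F)\big)^r$ the submodule generated by $h_1,\ldots,h_m$. Call $R$ \emph{good} if $h_1,\ldots,h_n$ already generate $\Jac(R)$.

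\medskip
\noindent\underline{Claim:} If $\nu\geq\lambda$ and $B_{\nu,z}$ is good, then $f_\nu$ is transverse at $z$.

\smallskip
\noindent Put $R=B_{\nu,z}$, with maximal ideal $\fm$. For every derivation $\xi$ of $R$, the class of $\xi\wt H=\sum_j\xi(w_j)h_j$ lies in $\Jac(R)$. Pick derivations $\zeta_1,\ldots,\zeta_n$ of $R$ whose values at $f_\nu(z)$ are the vectors $d_zf_\nu(\partial/\partial x_i)$. Then $\zeta_i\wt H\equiv h_i$ modulo $\fm\Jac(R)$, so by Nakayama's lemma the $\zeta_i\wt H$ generate $\Jac(R)$. Hence, for every $\xi$, there are $a_i\in R$ such that $\xi-\sum a_i\zeta_i$ lies in the localization of $\Theta_\nu$. Evaluation at $f_\nu(z)$ proves the claim.

\medskip
We use the claim in two ways.
\begin{enumerate}[label=\roman*)]
\item Suppose that $\cM_{\lambda,z}=0$. Then $\Jac(\cO_z)$ is generated by the $\partial H/\partial x_i$, which are congruent to the $h_i$ modulo $\fm_z\Jac(\cO_z)$. So $\cO_z$ is good by Nakayama's lemma. By Lemma~\ref{lem:descent}, some $B_{\mu,z}$ is good, and $f_\mu$ is transverse at $z$.
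\item Suppose that $f_\lambda$ is transverse at $z$. Then $\Theta_\lambda$ and $\partial/\partial w_1,\ldots,\partial/\partial w_n$ generate the derivations of $B_{\lambda,z}$, so this ring is good. Hence $B_{\nu,z}$ is good, and $f_\nu$ is transverse at $z$, for all $\nu\geq\lambda$.
\end{enumerate}
By i), the set $L$ is covered by finitely many open sets, on each of which some $f_\mu$ is transverse. By ii), any upper bound $\nu$ of these indices is as required.
\end{proof}

\section{Infinitesimal rigidity}\label{sec:inf}

We now show that semialgebraic moduli make the Kodaira--Spencer sheaves vanish. The setup is still that of \S\ref{subsec:presentations}.

\begin{thm}\label{thm:inf}
Let $W\subset\Omega$ be open. Assume that $X\cap W$ is isomorphic to an open subspace of a space $X'$ with semialgebraic moduli. Then $Z\cap W=\emptyset$.
\end{thm}

The proof uses two lemmas on Zariski closures of families of jets. The first one says that a set of positive measure in such a closure occurs on $X'$. The second one deduces that the tangent directions of the closure are trivial variations. On a zero-dimensional manifold, measure means counting measure.

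\begin{lemma}\label{lem:measure}
Let $\Delta\subset\CC^d$ be a polydisc, $c\colon\Delta\to\CC^l$ a holomorphic map, and $C$ the Zariski closure of $c(\Delta)$. If $\Sigma\supset c(\Delta)$ is a countable union of semialgebraic sets, then $\Sigma\cap C_\reg$ has positive measure in $C_\reg$.
\end{lemma}
\begin{proof}
Otherwise $\Sigma\cap C$ is a countable union of semialgebraic sets of real dimension less than $2\dim C$. A semialgebraic set has the same dimension as its real Zariski closure \cite[\S2.8]{bcr}. So each of these sets lies in the zero set of a real polynomial which does not vanish identically on $C$. By Baire's theorem and real analyticity, one of these polynomials $g$ satisfies $g\circ c=0$.

Write $g|_C=\sum_ja_j\overline{b_j}$ with regular functions $a_j,b_j\in\CC[C]$, the $a_j$ being linearly independent. The function
\[
(t,t')\longmapsto\sum_ja_j(c(t))\,\overline{b_j(c(t'))}
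\]
is holomorphic in $t$, antiholomorphic in $t'$ and zero on the diagonal. Hence it is zero. As $c(\Delta)$ is Zariski dense in $C$, the $a_j\circ c$ are linearly independent. It follows that $b_j\circ c=0$, and therefore $b_j=0$, for all $j$. This contradicts $g|_C\neq0$.
\end{proof}

Let $\pi\colon\cE_k^{\,r}\to\cE_{k-1}^{\,r}$ be the truncation. The analog of $\cT$ for a jet $P=(P',P'')\in\cE_k^{\,r}$ is the vector space
\[
T(P):=\sum_{i=1}^n\cE_{k-1}\frac{\partial P}{\partial y_i}+(P')\,\cE_{k-1}^{\,r}\subset\cE_{k-1}^{\,r}.
\]

\begin{lemma}\label{lem:tangent}
Let $X'$ be a space over $\CC^q$ and $C\subset\cE_k^{\,r}$ an irreducible algebraic subvariety. Assume that $\Sigma^k_{n,p}(X')\cap C_\reg$ is not a null set in $C_\reg$. Then there is a non-empty Zariski open subset $C^\circ\subset C_\reg$ on which $\dim T(P)$ is constant and
\begin{equation}\label{eq:tangent}
\pi(T_PC)\subset T(P).
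\end{equation}
\end{lemma}
\begin{proof}
Since $k\geq1$, only points of embedding dimension at most $n$ contribute to $\Sigma^k_{n,p}(X')$. Cover these points by countably many charts. Each chart is the subspace of an open set of $\CC^n$ defined by a tuple $F_*$ of holomorphic functions, and its map to $\CC^q$ is the restriction of a tuple $G_*$.

Two surjections from $\cE_k$ onto the same local algebra differ by an automorphism of $\cE_k$. Indeed, fix minimal generators of the maximal ideal of the target. For either surjection, lifts of these generators can be completed by elements of the kernel to a system of coordinates. Consequently, if $P$ comes from a point of a given chart, then
\begin{equation}\label{eq:equivalence}
P'=a\,(F_*\circ\psi),\qquad F_*\circ\psi=a'P',\qquad P''=G_*\circ\psi+b\,(F_*\circ\psi)
\end{equation}
over $\cE_k$. Here $a,a',b$ are matrices over $\cE_k$, and $\psi\colon\CC^n\to\CC^n$ is a polynomial map of degree at most $k$, with $\psi(0)$ in the chart and $d_0\psi$ invertible.

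Consider a holomorphic curve of solutions $(\psi,a,a',b,P)$ of \eqref{eq:equivalence}. Let $\delta$ denote either the derivative along this curve or one of the $\partial/\partial y_i$. In both cases, we obtain in $\cE_{k-1}^{\,r}$ that
\[
\delta P\equiv\begin{pmatrix}a\,(dF_*\circ\psi)\\ dG_*\circ\psi+b\,(dF_*\circ\psi)\end{pmatrix}\delta\psi\quad\text{mod }(P')\,\cE_{k-1}^{\,r}.
\]
The vectors $\partial\psi/\partial y_i$ form a basis of $\cE_{k-1}^{\,n}$. Expanding the velocity $\dot\psi$ in this basis shows that $\pi(\dot P)\in T(P)$.

The solutions of \eqref{eq:equivalence} with $P\in C_\reg$, for all charts together, form a countable union of complex manifolds. Their images in $C_\reg$ cover a set which is not null. By Sard's theorem, the same is true for the images of the points where the projection to $C_\reg$ is a submersion. At such an image point $P$, every vector of $T_PC$ is a velocity $\dot P$, so \eqref{eq:tangent} holds. The subset of $C_\reg$ defined by \eqref{eq:tangent} is constructible and not null, hence it contains a non-empty Zariski open set. Shrinking the latter makes $\dim T(P)$ constant.
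\end{proof}

We can now turn to the theorem. The idea is to impose on $S_\mu$ the polynomial relations satisfied by the jets of $H$ along $Z$.

\begin{proof}[Proof of Thm.~\ref{thm:inf}]
Suppose that $Z\cap W\neq\emptyset$.

\smallskip
\noindent\emph{Step 1: coordinates along $Z$.} Choose a regular point $z_0\in W$ of the reduced analytic set $Z$. By Lemma~\ref{lem:Z}, there is an index $\lambda$ with $Z=\supp\cM_\lambda$ near $z_0$. This support is analytic in a neighborhood of $K$. Hence Cartan's Theorem A gives $u_1,\ldots,u_{n-d}\in A$ which generate the ideal of $Z$ near $z_0$ and have independent differentials there. Complete them by $d$ of the linear coordinates, called $t=(t_1,\ldots,t_d)$, to a coordinate system $(t,u)$. We write $\fu$ for the ideal generated by the $u_j$. The cases $d=0$ and $d=n$ are allowed.

By the Nullstellensatz, a power of $\fu$ annihilates $\cM_{\lambda,z_0}$. By the Artin--Rees lemma, there is then an integer $k\geq1$ such that
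\begin{equation}\label{eq:AR}
\cM_\lambda\cap\fu^k\cQ=0
\end{equation}
at $z_0$, and by coherence also near $z_0$. We shrink $W$ to a polydisc in the coordinates $(t,u)$ on which all of this holds. Thus $Z\cap W=\Delta\times\{0\}$ for a polydisc $\Delta\subset\CC^d$.

\smallskip
\noindent\emph{Step 2: the jets along $Z$.} For $t\in\Delta$, let $c(t)\in\cE_k^{\,r}$ be the $k$-jet at $y=0$ of
\[
y\longmapsto H\big((t,0)+y\big),
\]
computed in the coordinates $(t,u)$. Then $c(\Delta)\subset\Sigma^k_{n,p}(X')$. The Zariski closure $C$ of $c(\Delta)$ is irreducible, and Lemmas~\ref{lem:measure} and \ref{lem:tangent} provide an open subset $C^\circ\subset C$. Pick $t_0$ with $c(t_0)\in C^\circ$, and set $z:=(t_0,0)\in Z$. We will show that $\cM_{\mu,z}=0$ for some $\mu$, contrary to the definition of $Z$.

Represent jets by polynomials of degree at most $k$, and let $\epsilon(P,u)\in\CC^r$ be the value of $P$ at $y=(0,u)$. The map $\epsilon$ is polynomial in $(P,u)$ and linear in $P$. Taylor's formula says that
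\begin{equation}\label{eq:taylor}
H\equiv\epsilon(c(t),u)\quad\text{mod }\fu^{k+1}.
\end{equation}

\noindent\underline{Claim:} If $v(t)\in T_{c(t)}C$ depends holomorphically on $t$ near $t_0$, then
\[
\epsilon(v(t),u)\in\cT_z+\fu^k\cO_z^r.
\]

\noindent Indeed, by \eqref{eq:tangent} and the constancy of $\dim T(c(t))$, we can write
\[
\pi(v(t))=\sum_{i=1}^na_i(t)\frac{\partial c(t)}{\partial y_i}+\sum_{j=1}^pc(t)_j\,b_j(t),
\]
with $a_i(t)\in\cE_{k-1}$ and $b_j(t)\in\cE_{k-1}^{\,r}$ holomorphic in $t$. The substitution $y=(0,u)$ is a ring homomorphism $\CC\{t-t_0\}\otimes\cE_{k-1}\to\cO_z/\fu^k$. It sends $c(t)_j$ to $F_j$, and $\partial c(t)/\partial y_i$ to the $i$-th partial derivative of $H$ in the coordinates $(t,u)$. The claim follows.

\smallskip
\noindent\emph{Step 3: the choice of $\mu$.} The functions $t_i,u_j$ lie in $A$, and their Jacobian determinant does not vanish at $z$. Therefore the partial derivatives with respect to $(t,u)$ preserve $A_z$. For $a\in A_z$, Taylor's formula shows that the element
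\[
\sum_{|\beta|\leq k}\frac{(-u)^\beta}{\beta!}\,\frac{\partial^\beta a}{\partial u^\beta}\in A_z
\]
is congruent to the function $a(t,0)$ modulo $\fu^{k+1}\cO_z$. Applying this to the derivatives of $H$, we see that every coordinate of $c(t)$ is congruent to an element of $A_z$. So for some $\mu\geq\lambda$, there exist $\wt c\in B_{\mu,z}\otimes\cE_k^{\,r}$ and $\wt u_j\in B_{\mu,z}$ with
\[
\wt c\circ f_\mu\equiv c(t)\quad\text{mod }\fu^{k+1},\qquad\wt u\circ f_\mu=u.
\]
Let $\Pi_1,\ldots,\Pi_s$ generate the ideal of $C$. In view of \eqref{eq:taylor} and the identities $\Pi_i(c(t))=0$, Lemma~\ref{lem:descent} allows us to increase $\mu$ so that, over $B_{\mu,z}$,
\begin{equation}\label{eq:relations}
\wt H\equiv\epsilon(\wt c,\wt u)\quad\text{and}\quad\Pi_i(\wt c)\equiv0\qquad\text{mod }(\wt u)^{k+1}.
\end{equation}

\smallskip
\noindent\emph{Step 4: differentiating the relations.} Let $\xi\in\Der_\CC(B_\mu)$, and write $\delta b:=(\xi b)\circ f_\mu\in\cO_z$ for $b\in B_{\mu,z}$. The derivation $\delta$ maps $(\wt u)^{k+1}$ into $\fu^k$. Expand
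\[
\delta\wt c\equiv\sum_{|\beta|<k}u^\beta v_\beta(t)\quad\text{mod }\fu^k.
\]
The second relation in \eqref{eq:relations} gives $\sum_\beta u^\beta\,d_{c(t)}\Pi_i(v_\beta(t))\in\fu^k$. Comparing coefficients, we find that $v_\beta(t)\in T_{c(t)}C$ for every $\beta$. The first relation, together with \eqref{eq:taylor}, gives
\[
\delta\wt H\equiv\sum_{|\beta|<k}u^\beta\,\epsilon(v_\beta(t),u)+\sum_j(\delta\wt u_j)\frac{\partial H}{\partial u_j}\quad\text{mod }\fu^k.
\]
By the claim, $\delta\wt H\in\cT_z+\fu^k\cO_z^r$. Since $\xi$ was arbitrary, Lemma~\ref{lem:Z} and \eqref{eq:AR} yield
\[
\cM_{\mu,z}\subset\cM_{\lambda,z}\cap\fu^k\cQ_z=0.
\]
This is the desired contradiction.
\end{proof}

\section{Rigidity and algebraization}\label{sec:rigidity}

So far, we know that the deformations of $X$ inside a suitable presentation are trivial to first order. In this section, we pass to actual triviality and obtain our main result.

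\begin{thm}\label{thm:main}
For a space $X$ over $\CC^q$, the following are equivalent:
\begin{enumerate}
\item $X$ has semialgebraic moduli,
\item $X$ is algebraic at every point.
\end{enumerate}
If $X$ is Stein, then they are also equivalent to:
\begin{enumerate}[resume]
\item every relatively compact open subspace of $X$ is isomorphic to an open subspace of an affine model.
\end{enumerate}
\end{thm}

We need two more results in the setup of \S\ref{subsec:presentations}. The first one is a tubular neighborhood theorem for transverse embeddings (see Prop.~\ref{prop:tube}). The second one uses it to replace $f_\nu$ by a Nash map without changing $X$ (see Prop.~\ref{prop:algebraize}).

\begin{prop}\label{prop:tube}
Let $L\subset\Omega$ be compact and convex, and assume that $f_\nu$ is transverse at all points of $L$. Then there exist an open neighborhood $U$ of $f_\nu(L)$ in $S_\nu$ and a holomorphic map $\rho\colon U\to\Omega$ such that $\rho\circ f_\nu=\mathrm{id}$ near $L$, and
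\[
V_\nu\cap U=\rho^{-1}(X)\ \text{as complex spaces},\qquad\wt G=\varphi\circ\rho\ \text{on}\ V_\nu\cap U.
\]
\end{prop}
\begin{proof}
Let $\xi\in\Theta_\nu$, with local holomorphic flow $\phi_s$. There are matrices $\alpha,\beta$ over $B_\nu$ such that $\xi\wt F=\alpha\wt F$ and $\xi\wt G=\beta\wt F$. Solving these linear differential equations along the flow gives
\begin{equation}\label{eq:flow}
\wt F\circ\phi_s=a\wt F,\qquad\wt G\circ\phi_s=\wt G+b\wt F,
\end{equation}
where the matrices $a,b$ are holomorphic in all variables and $a$ is invertible.

Choose a convex open neighborhood $\Omega'\Subset\Omega$ of $L$ on which $f_\nu$ is transverse. Let $\xi_1,\ldots,\xi_m$ generate $\Theta_\nu$, with flows $\phi^1,\ldots,\phi^m$. For $x\in\Omega'$ and small $s\in\CC^m$, set
\[
\Phi(x,s):=\phi^1_{s_1}\circ\cdots\circ\phi^m_{s_m}(f_\nu(x)).
\]
By transversality, the $\xi_i$ define a surjection from the trivial bundle $\Omega'\times\CC^m$ onto the normal bundle of $f_\nu$. Since $\Omega'$ is Stein, this surjection has a holomorphic right inverse $\sigma$.

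The map $\Psi(x,v):=\Phi(x,\sigma_xv)$ is defined near the zero section of the normal bundle. Along the zero section, it agrees with the embedding $f_\nu$ and has invertible differential. Hence it maps a neighborhood of $L$ biholomorphically onto an open set $U\subset S_\nu$. Let $\rho$ be $\Psi^{-1}$ followed by the bundle projection. Repeated use of \eqref{eq:flow} shows that $\wt F$ and $F\circ\rho$ generate the same ideal on $U$, and that $\wt G\equiv G\circ\rho$ modulo this ideal.
\end{proof}

\begin{prop}\label{prop:algebraize}
Let $L\subset\Omega\setminus Z$ be compact and convex. Then a neighborhood of $X\cap L$ in $X$ is isomorphic to an open subspace of an affine model.
\end{prop}
\begin{proof}
Choose $\nu$ as in Prop.~\ref{prop:transverse} and $\rho\colon U\to\Omega$ as in Prop.~\ref{prop:tube}. We drop the index $\nu$, and fix a closed algebraic embedding $S\subset\CC^l$.

We use the standard Nash retraction onto $S$, cf.\ \cite[Lemma~2.1]{dls}. Since $S$ is smooth and affine, $TS$ has an algebraic complement $N$ in $S\times\CC^l$. Denote its projection by $\pr\colon N\to S$. The morphism
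\[
\kappa\colon N\to\CC^l,\qquad(s,v)\mapsto s+v
\]
is injective on the zero section and has invertible differential there. So it maps a neighborhood $U_1\subset\pr^{-1}(U)$ of $f(L)$ biholomorphically onto an open set $U_2\subset\CC^l$. The map
\[
\tau:=\rho\circ\pr\circ(\kappa|_{U_1})^{-1}\colon U_2\to\Omega
\]
satisfies $\tau\circ f=\mathrm{id}$ on a compact convex neighborhood $L'$ of $L$.

Fix a convex open set $W$ with $L\subset W\Subset\operatorname{int}L'$. By the Oka--Weil theorem, $f$ can be approximated uniformly on $L'$ by polynomial maps $h\colon\CC^n\to\CC^l$. If $h$ is close enough to $f$, then $\psi:=\tau\circ h$ is defined on $L'$, and the Cauchy estimates show that it is $\mathcal{C}^1$-close to the identity on $W$. It is therefore a biholomorphism from $W$ onto an open set containing $L$.

Now consider the affine schemes
\[
M:=\{(x,\eta)\in\CC^n\times N:\ h(x)=\kappa(\eta)\},\qquad Y:=M\times_SV,
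\]
and equip $Y$ with the morphism $\wt G\circ\pr$ to $\CC^q$. The open subspace $M\cap(W\times U_1)$ is the graph of $(\kappa|_{U_1})^{-1}\circ h$, hence it is isomorphic to $W$. By Prop.~\ref{prop:tube}, this isomorphism takes $Y\cap(W\times U_1)$ to $W\cap\psi^{-1}(X)$, and $\wt G\circ\pr$ to $\varphi\circ\psi$. Thus $X\cap\psi(W)$ is isomorphic over $\CC^q$ to an open subspace of $Y$.
\end{proof}

\begin{cor}\label{cor:Z}
The set $Z$ consists exactly of the points at which $X$ is not algebraic.
\end{cor}
\begin{proof}
If $z\in X\setminus Z$, apply Prop.~\ref{prop:algebraize} to $L=\{z\}$. Conversely, if $X$ is algebraic at $z$, then a neighborhood of $z$ in $X$ has semialgebraic moduli by Lemma~\ref{lem:necessary}. So $z\notin Z$ by Thm.~\ref{thm:inf}.
\end{proof}

\begin{proof}[Proof of Thm.~\ref{thm:main}]
The implication $(2)\Rightarrow(1)$ is contained in Lemma~\ref{lem:necessary}, and $(3)\Rightarrow(2)$ is clear.

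$(1)\Rightarrow(2)$ Every point of $X$ has a neighborhood of the form considered in \S\ref{subsec:presentations}. The corresponding set $Z$ is empty by Thm.~\ref{thm:inf}, and we conclude by Cor.~\ref{cor:Z}.

$(2)\Rightarrow(3)$ Let $X_0\Subset X$ be open. By \ref{A:embedding}, a neighborhood of $\overline{X_0}$ is a closed subspace of an open polydisc. Choose smaller closed polydiscs $L$ and $K$ with $\overline{X_0}\subset L\subset\operatorname{int}K$. By Cartan's Theorems A and B, the ideal of this subspace is generated near $K$ by a finite tuple $F$, and $\varphi$ extends to a tuple $G$. We are now in the setup of \S\ref{subsec:presentations}. Cor.~\ref{cor:Z} shows that $Z=\emptyset$, so Prop.~\ref{prop:algebraize} applies to $L$.
\end{proof}

\begin{remark}
The proof shows more precisely that every failure of algebraicity looks like Whitney's example. The hypothesis on $X'$ entered Thm.~\ref{thm:inf} only through the conclusion of Lemma~\ref{lem:measure}. Hence, arbitrarily close to a non-algebraic point of $X$, there are a submanifold $\Delta\subset X$ of positive dimension and an integer $k$ with the following property: in the Zariski closure of the $k$-jets of $H$ along $\Delta$, almost no point occurs anywhere on $X$.
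\end{remark}

\section{Applications}\label{sec:app}

\subsection{Singularities without continuous moduli}

The criterion is easiest to verify when there are few singularity types.

\begin{cor}\label{cor:countable}
The points at which a space $X$ over $\CC^q$ is not algebraic form a closed analytic subset. Each non-empty relatively open part of this subset carries uncountably many pairwise non-isomorphic germs of $X$.
\end{cor}
\begin{proof}
The first statement follows from Cor.~\ref{cor:Z} and Lemma~\ref{lem:Z}. For the second one, apply Lemma~\ref{lem:necessary} and Thm.~\ref{thm:main} to open subspaces of $X$.
\end{proof}

\begin{cor}\label{cor:classes}
A complex space $X$ is algebraic at every point in each of the following cases:
\begin{enumerate}[label=\roman*)]
\item the local flows of holomorphic vector fields have countably many orbits on $X$,
\item $X$ has symplectic singularities,
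\item $X$ has dimension three and klt singularities.
\end{enumerate}
If $X$ is moreover Stein, then it is exhausted by open subspaces of affine models.
\end{cor}
\begin{proof}
In case i), the germs of $X$ along an orbit are isomorphic, so Cor.~\ref{cor:countable} applies. In case ii), the iterated singular loci stratify $X$ by smooth Poisson subspaces with non-degenerate bracket; see \cite[\S\S2--3]{kaledin}, and \cite[\S3]{bl} for the analytic setting. Hamiltonian flows are transitive on the connected components of the strata, so we are in case i). In case iii), the singularities of $X$ are finite quotient singularities outside a discrete set \cite[\S5]{gk}. Quotient singularities are algebraic, so Cor.~\ref{cor:countable} applies again. The last statement follows from Thm.~\ref{thm:main}.
\end{proof}

The dimension in iii) cannot be raised, as a variant of Whitney's example shows.

\begin{ex}
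Let $X$ be a small neighborhood of the origin in the hypersurface of $\CC^5$ given by
\[
x_1^3+x_2^3+x_3^3+x_4^3+t\,m_1+(e^t-1)\,m_2=0,\qquad m_1=x_1x_2x_3,\quad m_2=x_2x_3x_4.
\]
Its slice $t=0$ is the cone over a smooth cubic surface, which is a rational singularity. By \cite{elkik}, the hypersurface $X$ has rational, hence canonical, singularities. With $\tau$ as the variable along the $t$-axis, the $4$-jets of the equation along this axis are
\[
P_{a,b}=\sum x_i^3+(a+\tau)\,m_1+\big(b+(b+1)\tau\big)\,m_2,\qquad(a,b)=(t,e^t-1).
\]
Their Zariski closure is the plane of all $P_{a,b}$. If $X$ were algebraic at the origin, then Lemmas~\ref{lem:necessary}, \ref{lem:measure} and \ref{lem:tangent} would give $m_1=\partial P_{a,b}/\partial a\in T(P_{a,b})$ for general $(a,b)$. Setting $\tau=0$, we would get
\[
m_1\in\CC\cdot\big(m_1+(b+1)m_2\big)
\]
modulo the Jacobian ideal of the cubic $\sum x_i^3+am_1+bm_2$. But $m_1$ and $m_2$ are linearly independent modulo this ideal for $(a,b)=(0,0)$, and hence for all small $(a,b)$. So $X$ is not algebraic at the origin.
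\end{ex}

\subsection{Compact real analytic spaces}

By a real analytic subspace of $\RR^n$, we mean one defined by a coherent sheaf of ideals.

\begin{thm}\label{thm:real}
Let $X_\RR\subset\RR^n$ be a compact real analytic subspace and $\varphi\colon X_\RR\to\RR^q$ an analytic map. Assume that the complexification of every germ of $(X_\RR,\varphi)$ is algebraic. Then there exist an affine scheme $Y$ of finite type over $\RR$ and an analytic isomorphism of $X_\RR$ onto a union of connected components of $Y(\RR)$, under which $\varphi$ becomes a polynomial map.
\end{thm}
\begin{proof}
Choose a closed cube $L\subset\RR^n$ containing $X_\RR$. By the real versions of Theorems A and B \cite{cartan}, there are real analytic tuples $F$ and $G$ near $L$ which define $X_\RR$ and extend $\varphi$. They are holomorphic near a product of rectangles $K$ that is invariant under conjugation and contains $L$ in its interior. This puts us in the setup of \S\ref{subsec:presentations}.

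We have $A=A_\RR\otimes_\RR\CC$, where $A_\RR$ consists of the functions commuting with conjugation. By faithfully flat descent, $A_\RR$ is Noetherian and regular. We apply \ref{A:popescu} to $A_\RR$, and take for $(B_\lambda)$ the complexification of the resulting system, with real lifts of $H$ and of the coordinates. Then $S_\lambda$, $V_\lambda$ and $\Theta_\lambda$ are defined over $\RR$, and $f_\lambda$ commutes with conjugation.

By Cor.~\ref{cor:Z}, the hypothesis means that $Z\cap L=\emptyset$. We go through the proofs of Prop.~\ref{prop:tube} and Prop.~\ref{prop:algebraize} with the following choices. The generators $\xi_i$, the embedding $S\subset\CC^l$ and the complement $N$ are taken over $\RR$. All neighborhoods are taken invariant under conjugation. The right inverse $\sigma$ and the polynomial map $h$ are averaged with their conjugates. Then $Y$ and its morphism to affine $q$-space are defined over $\RR$, and the open embedding into $Y$ commutes with conjugation. It restricts to an open embedding $X_\RR\to Y(\RR)$. The image is compact, so it is a union of connected components.
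\end{proof}

If $X_\RR$ is a compact Nash submanifold $M$, then its image in $Y(\RR)$ is a compact Nash manifold diffeomorphic to $M$. Diffeomorphic compact Nash manifolds are Nash diffeomorphic \cite[\S8.9]{bcr}, which proves the Corollary in the Introduction.

\appendix
\section{Stein compacta and N\'eron desingularization}

Besides Cartan's Theorems A and B and the Oka--Weil theorem, the proof of the Main Theorem uses the following known results.

\begin{enumerate}[label=(A\arabic*),leftmargin=3em]
\item\label{A:frisch} If $K\subset\CC^n$ is a compact semianalytic set with a basis of Stein neighborhoods, then $A=\cO(K)$ is Noetherian \cite{frisch}. By Theorem B, its maximal ideals correspond to the points $z\in K$, and the local homomorphism $A_z\to\cO_z$ induces an isomorphism of completions. Hence $A$ is regular and $A_z\to\cO_z$ is faithfully flat.

\item\label{A:popescu} A regular homomorphism of Noetherian rings is a directed colimit of smooth homomorphisms of finite type \cite{popescu}. In particular, a regular Noetherian algebra over a field of characteristic zero is a directed colimit of smooth algebras of finite type over that field. The maps in this system need not be injective.

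\item\label{A:noether} A decreasing directed family of closed analytic subsets of a complex space is stationary on every relatively compact subset \cite[Ch.~5, \S6]{cas}.

\item\label{A:embedding} Every compact subset of a Stein space has an open neighborhood isomorphic to a closed subspace of an open polydisc. Indeed, the compact set lies in a relatively compact analytic polyhedron, which global functions map properly to a polydisc \cite{stein}. One obtains a closed embedding by adding finitely many rescaled global functions which separate points and span the cotangent spaces on the closure of the polyhedron.
\end{enumerate}

\begin{thebibliography}{99}

\bibitem{adkins} W.~A. Adkins, \emph{Local algebraicity of some analytic hypersurface}, Proc. Amer. Math. Soc. \textbf{79} (1980), 546--548.

\bibitem{artin} M.~Artin, \emph{Algebraic approximation of structures over complete local rings}, Publ. Math. IH\'ES \textbf{36} (1969), 23--58.

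\bibitem{bl} B.~Bakker and C.~Lehn, \emph{The global moduli theory of symplectic varieties}, J. Reine Angew. Math. \textbf{790} (2022), 223--265.

\bibitem{bpr} M.~Bilski, A.~Parusi\'nski and G.~Rond, \emph{Local topological algebraicity of analytic function germs}, J. Algebraic Geom. \textbf{26} (2017), 177--197.

\bibitem{bcr} J.~Bochnak, M.~Coste and M.-F. Roy, \emph{Real algebraic geometry}, Springer, 1998.

\bibitem{bk} J.~Bochnak and W.~Kucharz, \emph{Local algebraicity of analytic sets}, J. Reine Angew. Math. \textbf{352} (1984), 1--14.

\bibitem{bks} J.~Bochnak, W.~Kucharz and M.~Shiota, \emph{On algebraicity of global real analytic sets and functions}, Invent. Math. \textbf{70} (1982), 115--156.

\bibitem{cartan} H.~Cartan, \emph{Vari\'et\'es analytiques r\'eelles et vari\'et\'es analytiques complexes}, Bull. Soc. Math. France \textbf{85} (1957), 77--99.

\bibitem{crs} M.~Coste, J.~M. Ruiz and M.~Shiota, \emph{Approximation in compact Nash manifolds}, Amer. J. Math. \textbf{117} (1995), 905--927.

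\bibitem{damon} J.~Damon, \emph{Deformations of sections of singularities and Gorenstein surface singularities}, Amer. J. Math. \textbf{109} (1987), 695--721.

\bibitem{dls} J.-P. Demailly, L.~Lempert and B.~Shiffman, \emph{Algebraic approximations of holomorphic maps from Stein domains to projective manifolds}, Duke Math. J. \textbf{76} (1994), 333--363.

\bibitem{elkik} R.~Elkik, \emph{Singularit\'es rationnelles et d\'eformations}, Invent. Math. \textbf{47} (1978), 139--147.

\bibitem{frisch} J.~Frisch, \emph{Points de platitude d'un morphisme d'espaces analytiques complexes}, Invent. Math. \textbf{4} (1967), 118--138.

\bibitem{gk} P.~Graf and T.~Kirschner, \emph{Finite quotients of three-dimensional complex tori}, Ann. Inst. Fourier \textbf{70} (2020), 881--914.

\bibitem{stein} H.~Grauert and R.~Remmert, \emph{Theory of Stein spaces}, Springer, 1979.

\bibitem{cas} H.~Grauert and R.~Remmert, \emph{Coherent analytic sheaves}, Springer, 1984.

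\bibitem{kaledin} D.~Kaledin, \emph{Symplectic singularities from the Poisson point of view}, J. Reine Angew. Math. \textbf{600} (2006), 135--156.

\bibitem{kucharz} W.~Kucharz, \emph{Power series and smooth functions equivalent to a polynomial}, Proc. Amer. Math. Soc. \textbf{98} (1986), 527--533.

\bibitem{lempert} L.~Lempert, \emph{Algebraic approximations in analytic geometry}, Invent. Math. \textbf{121} (1995), 335--353.

\bibitem{mather} J.~N. Mather, \emph{Stability of $C^\infty$ mappings, III: Finitely determined map-germs}, Publ. Math. IH\'ES \textbf{35} (1968), 127--156.

\bibitem{moser} J.~Moser, \emph{On the volume elements on a manifold}, Trans. Amer. Math. Soc. \textbf{120} (1965), 286--294.

\bibitem{mostowski} T.~Mostowski, \emph{Topological equivalence between analytic and algebraic sets}, Bull. Polish Acad. Sci. Math. \textbf{32} (1984), 393--400.

\bibitem{popescu} D.~Popescu, \emph{General N\'eron desingularization and approximation}, Nagoya Math. J. \textbf{104} (1986), 85--115.

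\bibitem{stout} E.~L. Stout, \emph{Algebraic domains in Stein manifolds}, Contemp. Math. \textbf{32} (1984), 259--266.

\bibitem{tougeron} J.-C. Tougeron, \emph{Solutions d'un syst\`eme d'\'equations analytiques r\'eelles et applications}, Ann. Inst. Fourier \textbf{26} (1976), 109--135.

\bibitem{whitney} H.~Whitney, \emph{Local properties of analytic varieties}, in: Differential and combinatorial topology, Princeton Univ. Press, 1965, 205--244.

\end{thebibliography}

\end{document}
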